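# Gaps between sums of two squares exceed every multiple of log X

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G(X)$ be the largest gap between consecutive sums of two squares up to $X$. Richards proved in 1982 that $G(X)\gg\log X$, and later work improved the constant. We prove that $G(X)/\log X\to\infty$. The same holds for the values of every binary quadratic form of non-square discriminant.

## 1. Introduction

Turán showed that $G(X)\gg\log X/\log\log X$, and Erdős [2] improved this to $G(X)\gg\log X/\sqrt{\log\log X}$. Richards [12] proved $G(X)\ge(\frac14-o(1))\log X$. The best previous bound that I know of, due to Dietmann, Elsholtz, Kalmynin, Konyagin and Maynard [1], is
$$G(X)\ge\left(\tfrac{390}{449}-o(1)\right)\log X .$$
For other discriminants, [12] and [1] likewise give a constant multiple of $\log X$. Ghidelli [3], who proved that gaps are unbounded for sums of three cubes and of four fourth powers, singles out the order of growth of $G(X)$ as an important open problem. We show that this order is larger than $\log X$.

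**Theorem 1.** *Let $D_1,\dots,D_h$ be discriminants such that no product of an odd number of them is a square, and let $A\ge1$. If $X$ is large enough, every interval of length $X$ contains at least $A\log X$ consecutive integers, none of which is represented by an integral binary quadratic form of any of these discriminants. In particular,*
$$\lim_{X\to\infty}\frac{G(X)}{\log X}=\infty .$$

The hypothesis holds for a single non-square discriminant, and for any finite set of negative discriminants. The proof is ineffective and gives no explicit rate of growth.

The constructions in [12, 1] produce a gap of length $H$ by solving congruences whose total modulus is exponential in $H$. Our main step finds solutions far smaller than the total modulus. Write $p\,\|\,n$ if $p\mid n$ and $p^2\nmid n$.

**Theorem 2.** *Let $\mathcal I$ be a set of primes with counting function asymptotic to $\delta x/\log x$, where $\delta>0$. Let $C\in\mathbb N$ and $0<\varepsilon<1$. There is $L_0$ such that the following holds for all large integers $H$.*

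*Let $P$ be an arithmetic progression with at least $e^{\varepsilon H}$ terms, whose common difference has no prime factor greater than $H$. Then there is $y\in P$ such that, for every $s=cq\le H$ with $1\le c\le C$ and $q$ prime, some $p\in\mathcal I\cap(H,L_0H]$ satisfies $p\,\|\,y-s$.*

**Method.** We build a nonnegative weight on $P$ under which the residues $y\bmod p$ are biased towards the targets $s$, while remaining almost independent in large groups. The bias is introduced gradually, passing through integers free of larger and larger small primes and ending with the primes. Terms of the weight involving few moduli are evaluated by the Chinese remainder theorem. Terms involving many moduli can have period far longer than $P$. We bound them by repeated differencing along Bohr sets.

The reduction in §2 is Richards's construction, stopped early. The differencing is a form of the $q$-analogue of van der Corput's method of Heath-Brown [6] and Graham and Ringrose [4]. Comparing Cramér models of different levels is suggested by Tao and Teräväinen [13]. A nonnegative weight of a different kind replaces a final use of the Chinese remainder theorem in the recent work [11] on prime gaps. The one deep input is the Gowers uniformity of the primes, in the quantitative form due to Leng [8].

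**Notation.** Throughout, $H$ is a large integer and
$$m=H/\log H .$$
The letters $p,q,\ell$ denote primes, and $q_J=\prod_{p\in J}p$ for a set $J$ of primes. We write $\mathbb E$ for an average, taken over a period if no range is given. We often use the bound
$$\sum_{|J|\le b}\ \prod_{i\in J}w_i\le\gamma^{-b}\exp\Big(\gamma\sum_i w_i\Big)\qquad(w_i\ge0,\ 0<\gamma\le1).\tag{1}$$

## 2. Theorem 2 implies Theorem 1

Put $D=4|D_1\cdots D_h|$, and regard $\chi_i=(\frac{D_i}{\cdot})$ as a character modulo $D$. No product of an odd number of the $\chi_i$ is principal. By duality there is $a\in[1,D]$ with $\chi_i(a)=-1$ for all $i$.

If $\chi_i(p)=-1$, a form of discriminant $D_i$ has no nontrivial zero modulo $p$. It therefore represents no integer of odd $p$-adic valuation.

Let $\varepsilon=1/(10AD)$, $C=\lceil1/\varepsilon\rceil$ and $H=\lfloor(\log X)/(5\varepsilon)\rfloor$. Let $\mathcal I$ be the set of primes congruent to $a$ modulo $D$. Put
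$$M=\prod_{p\le\varepsilon H,\ p\nmid D}p^{e_p},$$
where $p^{e_p}$ is the least power of $p$ exceeding $H$. Then $M\le H^{2\pi(\varepsilon H)}\le e^{3\varepsilon H}$.

There are at least $e^{\varepsilon H}$ integers $n$ with $Dn\equiv a\pmod M$ for which $[n,n+H]$ lies in the given interval. The corresponding numbers $y=a-Dn$ are multiples of $M$ and form a progression of difference $DM$. Choose one of them by Theorem 2.

Let $0\le j<\lfloor H/D\rfloor$ and put $s=a+Dj\le H$, so that $D(n+j)=s-y$. Fix $i$. Since $\chi_i(s)=-1$, some prime $q$ with $\chi_i(q)=-1$ divides $s$ to an odd power.

- If $q\le\varepsilon H$, then $q^{e_q}\mid y$ and $q^{e_q}>s$. So $q$ divides $n+j$ to the same odd power.
- If $q>\varepsilon H$, then $s=cq$ with $c\le C$. So $p\,\|\,n+j$ for some $p\in\mathcal I$.

In either case $n+j$ is not represented by a form of discriminant $D_i$. Finally, $\lfloor H/D\rfloor\ge A\log X$. ∎

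## 3. Rough numbers and primes

Put $Z=\exp((\log H)^{1/10})$ and $V(z)=\prod_{\ell\le z}(1-1/\ell)\asymp1/\log z$. Let $\mathcal R(z)$ be the set of integers in $[1,H]$ with no prime factor $\le z$.

For $F:\mathbb Z\to\mathbb R$ supported on $[1,H]$, and for $h\in\mathbb Z^k$, put
$$\Gamma_F(h)=\frac1H\sum_{u\in\mathbb Z}\ \prod_{\omega\in\{0,1\}^k}F(u+\omega\cdot h).$$
By the definition of the Gowers norm,
$$\|F\|_{U^{k+1}[H]}^{2^{k+1}}\asymp_k H^{-k}\sum_{h\in\mathbb Z^k}\Gamma_F(h)^2.\tag{2}$$

Besides the prime number theorem, with its classical error term and in fixed progressions, we use two known results.

**(F) The fundamental lemma of the sieve** [7, Ch. 6]. Fix $d$ and let $z\le Z$. From an interval of $N\le H$ integers, remove $n_\ell\le d$ residue classes modulo each prime $\ell\le z$. The number of integers remaining is
$$N\prod_{\ell\le z}(1-n_\ell/\ell)+O_d(HZ^{-2}).$$

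**(U) Uniformity of the primes.** For fixed $k$ and $A$, the von Mangoldt function satisfies
$$\big\|\Lambda-V(Z)^{-1}1_{\mathcal R(Z)}\big\|_{U^{k+1}[H]}\ll_{k,A}(\log H)^{-A}.$$

Leng [8, Theorem 6], using the inverse theorem of Leng, Sah and Sawhney [9], proves the bound $\ll_k\exp(-(\log H)^{c_k})$ when the model is corrected for a possible Siegel zero. See also [10, Proposition 4.6]. By [13, Theorem 2.5], the norm of the correction is bounded by a negative power of the exceptional conductor. Siegel's theorem then gives (U).

For $2\le z\le Z$ define
$$\Lambda_z=\frac{H}{|\mathcal R(z)|}1_{\mathcal R(z)}.$$
Define $\Lambda_\infty(u)=\kappa\log u$ for primes $u\in(\sqrt H,H]$, and $\Lambda_\infty(u)=0$ otherwise, with $\kappa$ chosen so that $\sum_u\Lambda_\infty(u)=H$. We have $|\mathcal R(z)|=HV(z)(1+O(Z^{-3/2}))$, and $\kappa=1+O_A((\log H)^{-A})$ for every $A$.

With $k$ fixed, call $F$ **$(\theta,\tau)$-mixing** if $|\Gamma_F(h)|>\theta$ for at most $\tau H^k$ vectors $h\in\mathbb Z^k$. It will be essential that $\tau$ is far smaller than $\theta$ in part (a) below.

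**Lemma 3.** *Fix $k$ and $A$, and let $H$ be large.*

*(a) If $z_0(k)\le z<z'\le Z$ and $\log z'\le(\log z)^2$, then $\Lambda_{z'}-\Lambda_z$ is $(z^{-1/3},\,e^{-\sqrt z}+H^{-1/2})$-mixing.*

*(b) The function $\Lambda_\infty-\Lambda_Z$ is $((\log H)^{-A},(\log H)^{-2A})$-mixing.*

*Proof.* (a) Only vectors with all $|h_i|<H$ matter. Put $n=\lceil\sqrt z\rceil$. Call such a vector $h$ good if, for every nonzero $e\in\{0,\pm1\}^k$, the integer $e\cdot h$ is nonzero and has fewer than $n$ distinct prime factors in $(z,z']$.

Since $\sum_{z<\ell\le z'}1/\ell\le\log\log z+O(1)$, the number of positive integers up to $kH$ with at least $n$ such factors is at most
$$kH(\log\log z+O(1))^n/n!\le kHe^{-2n}.$$
Hence only $O_k(H^k(e^{-2n}+H^{-1}))$ vectors fail to be good, which is acceptable.

Let $h$ be good. The integers $u$ with all $u+\omega\cdot h\in[1,H]$ form an interval, with $N$ elements say. For $\Omega\subseteq\{0,1\}^k$, (F) gives
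$$\frac1H\sum_u\prod_{\omega\in\Omega}\Lambda_{z'}(u+\omega\cdot h)\prod_{\omega\notin\Omega}\Lambda_z(u+\omega\cdot h)
=\frac NH\,\mathfrak S\prod_{z<\ell\le z'}\frac{1-n_\ell/\ell}{(1-1/\ell)^{|\Omega|}}+O_k(Z^{-1}).$$
Here $n_\ell$ counts the distinct classes $\omega\cdot h\bmod\ell$ with $\omega\in\Omega$. The factor $\mathfrak S\in[0,V(z)^{-2^k}]$ comes from the primes up to $z$ and does not depend on $\Omega$.

We have $n_\ell=|\Omega|$ for all but at most $3^kn$ primes in $(z,z']$. The product over $\ell$ is therefore $1+O_k(z^{-1/2})$. Summing over $\Omega$ with signs $(-1)^{|\Omega|}$ cancels the main terms and leaves
$$\Gamma_{\Lambda_{z'}-\Lambda_z}(h)\ll_k z^{-1/2}(\log z)^{2^k}.$$
This proves (a).

(b) The function $\Lambda_\infty-\Lambda_Z$ differs from the function in (U) by two terms. One is uniformly smaller than every negative power of $\log H$. The other is $O(\log H)$ and is supported on $O(\sqrt H)$ points. So $\Lambda_\infty-\Lambda_Z$ also satisfies the bound in (U), for every exponent. Now apply (2) and Markov's inequality. ∎

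## 4. Cancellation in sums much shorter than their period

Fix a smooth $\psi:\mathbb R\to[0,1]$, equal to $1$ on $[0,1]$ and supported on $[-1,2]$. The **window of modulus $W$** is the function
$$u\mapsto\psi(u/H)\,1_{(u,W)=1}.$$
For $p>10H$, we regard a function supported on $[-H,2H]$ as a function modulo $p$ by extending it periodically.

**Lemma 4.** *Let $0<\sigma<1$, $K\ge1$ and $k=\lceil30K/\sigma\rceil$. There is a constant $C_k$ with the following property. Let $L\ge10$ and $W\in\mathbb N$, put $N=\lceil C_kL^2W\rceil$, and let $H$ be large in terms of $\sigma,K,L,W$.*

*Let $\mathcal Q$ and $B\subseteq I$ be sets of primes in $(10H,LH]$, with $|I|\le2Km$ and $|B|\le\sigma m/10$. For each of these primes let $u_p(t)=c_pt+d_p\bmod p$, where $p\nmid c_p$. For $p\in\mathcal Q$ let $a_p$ be a window whose modulus divides $W$. For any family $\mathcal F$ of subsets of $\mathcal Q$, put*
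$$\eta(t)=\sum_{\mathcal A\in\mathcal F}\ \prod_{p\in\mathcal A}a_p(u_p(t))\prod_{p\in\mathcal Q\setminus\mathcal A}\big(1-a_p(u_p(t))\big).\tag{3}$$

*For $p\in I$ let $\varphi_p$ be a real function modulo $p$ with $|\varphi_p|\le Y$, where $1\le Y\le(\log H)^2$. Suppose that for $p\in B$ it is the periodic extension of a $(\theta,\tau)$-mixing function, where $0<\theta,\tau\le1$ and*
$$N^{2kLm}(4\tau)^{|B|/2}\le\theta^{|B|/2}.\tag{4}$$
*Then, for every integer $T\ge e^{2\sigma H}$,*
$$\Big|\mathbb E_{1\le t\le T}\ \eta(t)\prod_{p\in I}\varphi_p(u_p(t))\Big|\le e^{2m}Y^{2Km}\theta^{|B|/2^{k+1}}+e^{-\sigma H}.\tag{5}$$

*Proof.* **Step 1: the shifts.** There are at most $2Lm$ primes up to $LH$. Partition $I\setminus B$ into sets $I_1,\dots,I_k$, possibly empty, of size at most $\sigma m/10$. Then $q_B$ and each $q_{I_i}$ are at most $e^{\sigma H/5}$.

Divide $\mathbb R/\mathbb Z$ into $N$ equal arcs, and let $\overline W_p$ be the inverse of $W$ modulo $p$. For each $i$, classify the integers $h\in\{q_{I_i},2q_{I_i},\dots,q_Bq_{I_i}\}$ by the arcs containing the points $c_p\overline W_ph/p$, for $p\in\mathcal Q\cup B$. Take a largest class, and translate it by subtracting one of its elements. The resulting set $\mathcal H_i$ has these properties:

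- Its elements are multiples of $q_{I_i}$, of absolute value at most $e^{2\sigma H/5}$.
- Its elements are distinct modulo $q_B$, and $|\mathcal H_i|\ge q_BN^{-2Lm}$.
- For $h\in\mathcal H_i$ and $p\in\mathcal Q\cup B$, we have $c_ph\equiv v_p(h)\pmod p$, where $W\mid v_p(h)$ and $|v_p(h)|\le Wp/N\le H/(C_kL)$.

Replacing $t$ by $t+h_1+\dots+h_k$, with $h_i\in\mathcal H_i$, changes the average in (5) by at most $2ke^{2\sigma H/5}Y^{2Km}/T\le e^{-\sigma H}$. We make this replacement and average over all the $h_i$.

**Step 2: separating variables in $\eta$.** For a function $g$ on $\mathcal H_1\times\dots\times\mathcal H_k$, let $\|g\|_\otimes$ be the infimum of $\sum_j|\gamma_j|$ over all representations
$$g=\sum_j\gamma_j\prod_{i=1}^k b_{ij}(h_i)$$
with complex functions $|b_{ij}|\le1$. This is a submultiplicative norm.

Fix $t$ and $p\in\mathcal Q$. Let $u\in(-p/2,p/2)$ represent $u_p(t)$, and let $W'$ be the modulus of $a_p$. If $C_k\ge k$, then $\sum_i|v_p(h_i)|\le H/10$, and so
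$$a_p\big(u_p(t+h_1+\dots+h_k)\big)=1_{(u,W')=1}\,\psi\Big(\frac{u+\sum_iv_p(h_i)}H\Big).$$
Telescoping the product gives
$$\Big\|\prod_{j=1}^k e^{2\pi i\xi v_p(h_j)/H}-1\Big\|_\otimes\le\frac{2\pi k|\xi|}{C_kL}.$$
Choose $C_k\ge8\pi k\int|\xi\widehat\psi(\xi)|\,d\xi$. By Fourier inversion, the shifted window differs from the constant $a_p(u_p(t))\in[0,1]$ by a function of norm at most $1/(4L)$. The norms of the shifted $a_p$ and $1-a_p$ therefore sum to at most $1+1/(2L)$. Hence
$$\|\eta(t+h_1+\dots+h_k)\|_\otimes\le(1+1/(2L))^{2Lm}\le e^m.\tag{6}$$

**Step 3: differencing.** Let $\Phi(t)=\prod_{p\in B}\varphi_p(u_p(t))$. Suppose that $|b_i|\le1$ and that $b_i(h_1,\dots,h_k)$ does not depend on $h_i$. Then $k$ applications of Cauchy–Schwarz give the box inequality [5, Appendix B]:
$$\Big|\mathbb E_h\,\Phi\Big(t+\sum_ih_i\Big)\prod_ib_i\Big|^{2^k}\le\Box(t):=\mathbb E_{h^0,h^1}\prod_{\omega\in\{0,1\}^k}\Phi\Big(t+\sum_ih_i^{\omega_i}\Big).$$
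Here $h_i^0,h_i^1$ range independently over $\mathcal H_i$.

The shifted product of the $\varphi_p$ over $p\in I_i$ does not depend on $h_i$, because $q_{I_i}\mid h_i$. Since $k\ge2$, a function of a single variable $h_j$ can be absorbed into some $b_i$. By (6) and Jensen's inequality, the shifted average is at most
$$e^mY^{|I\setminus B|}\big(\mathbb E_{t\le T}\Box(t)\big)^{1/2^k}\tag{7}$$
in absolute value.

The function $\Box$ is nonnegative and has period $q_B\le T$. By the Chinese remainder theorem,
$$\mathbb E_{t\le T}\Box(t)\le2\,\mathbb E\,\Box=2\,\mathbb E_{h^0,h^1}\prod_{p\in B}\frac Hp\,\Gamma_{\varphi_p}(w_p),\qquad w_p=\big(v_p(h_i^1)-v_p(h_i^0)\big)_{i\le k}.$$
There is no wraparound modulo $p$, since $\|w_p\|_1\le H$.

Given $h^0$, the tuple $(w_p\bmod p)_{p\in B}$ takes each value with probability at most $N^{2kLm}q_B^{-k}$. The vectors $w$ with $|\Gamma_{\varphi_p}(w)|>\theta$ occupy a proportion at most $\tau$ of $(\mathbb Z/p\mathbb Z)^k$. So the probability that $|\Gamma_{\varphi_p}(w_p)|>\theta$ for at least half of the $p\in B$ is at most
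$$N^{2kLm}2^{|B|}\tau^{|B|/2}\le\theta^{|B|/2},$$
by (4). Since always $|\Gamma_{\varphi_p}|\le Y^{2^k}$, we obtain $\mathbb E_{t\le T}\Box(t)\le4Y^{2^k|B|}\theta^{|B|/2}$. Inserting this in (7) proves (5). ∎

## 5. The weight

Fix $\mathcal I$ and $C$ as in Theorem 2. Let $S$ be the set of integers $s=cq\in(C\sqrt H,H]$ with $1\le c\le C$ and $q$ prime. Then $|S|\le2Cm$.

**Proposition 5.** *There is $C_1\ge1$, depending only on $\delta$ and $C$, with the following property. Given $0<\sigma<1/10$ and $\lambda\ge1$, there is $L_0$ such that for all large $H$ there exist a set $\mathcal P\subseteq\mathcal I\cap(10H,L_0H]$, a product probability measure $\mu$ on $\prod_{p\in\mathcal P}\mathbb Z/p^2\mathbb Z$, and a function $\nu:\mathbb Z\to[0,\infty)$ satisfying:*

*(i) For every $s\in S$,*
$$\lambda\le\sum_{p\in\mathcal P}\mu(p\,\|\,y-s)\le C_1\lambda.$$

*(ii) Let $P$ be a finite progression with at least $e^{10\sigma H}$ terms and difference coprime to $q_{\mathcal P}$. Let $J\subseteq\mathcal P$ with $|J|\le\sigma m$, and let $E$ be an event depending only on $y\bmod q_J^2$. Then*
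$$\big|\mathbb E_{y\in P}\,\nu(y)1_E(y)-\mu(E)\big|\le e^{-m}\mu(E).$$

The rest of this section proves the proposition.

### 5.1. Parameters and proof of (i)

Choose $C_0$ and then $C_1$ large in terms of $\delta$ and $C$. Put
$$K=C_1\lambda e^{5/\sigma},\qquad k=\lceil30K/\sigma\rceil,\qquad\alpha=\frac{\sigma}{480K2^k},\qquad R=C\lceil C_0\lambda/\alpha\rceil.$$
Choose $z_1$ large in terms of all these, and finally let $H$ be large.

Define $z_{j+1}=\min\{\exp((\log z_j)^2),Z\}$ up to the first index $r$ with $z_r=Z$, and put $z_{r+1}=\infty$. Then $R<r\le\log H$, and $z_1,\dots,z_R$ do not depend on $H$. For $i\le R$ put
$$\mathcal P_i=\mathcal I\cap(z_i^{\alpha/2}H,\,z_i^\alpha H],\qquad W_i=\prod_{\ell\le z_i^{1/4}}\ell,\qquad\rho_i=\frac{|\mathcal R(z_i)|}H\asymp\frac1{\log z_i}.$$
Put $\mathcal P_i=\varnothing$ for $i>R$, and write $\mathcal P_{\le j}=\bigcup_{i\le j}\mathcal P_i$. We take $\mathcal P=\mathcal P_{\le R}$ and $L_0=z_R^\alpha$. The blocks $\mathcal P_i$ are disjoint and lie above $10H$. Partial summation gives
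$$\sum_{p\in\mathcal P_i}\frac1p=\Big(\frac\delta2+o(1)\Big)\frac{\alpha\log z_i}{\log H}\qquad(i\le R).\tag{8}$$

Let $c(i)\in[1,C]$ be congruent to $i$ modulo $C$. For $p\in\mathcal P_i$ put $u_p(y)=c(i)^{-1}y\bmod p$. Let $a_p(y)$ be the window of modulus $W_i$ evaluated at $u_p(y)$, and define
$$f_{p,j}(y)=\rho_i(\Lambda_{z_j}-\Lambda_{z_i})(u_p(y))\qquad(i\le j\le r+1).$$
The window dominates $\rho_i\Lambda_{z_i}=1_{\mathcal R(z_i)}$, and each $\Lambda_{z_j}$ has sum $H$. Hence
$$f_{p,i}=0,\qquad\mathbb Ef_{p,j}=0,\qquad a_p+f_{p,j}\ge0,\qquad\mathbb E|f_{p,j+1}-f_{p,j}|\le2\,\mathbb Ea_p.\tag{9}$$
Also $\mathbb Ea_p\ll H/(p\log z_i)$. By (8), each block contributes $O(\alpha m)$ to $\sum_p\mathbb Ea_p$, with an absolute constant. Since $R\alpha\le2CC_0\lambda$, we have
$$\sum_{p\in\mathcal P}\mathbb Ea_p\le C_1\lambda m.\tag{10}$$

Let $g_p=1+f_{p,r+1}\ge0$. Let $\mu$ be the product measure whose factor at $p$ gives mass $g_p(y)/p^2$ to the class $y\bmod p^2$. Then
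$$\mu(p\,\|\,y-s)=g_p(s)(p-1)/p^2.$$
For $p\in\mathcal P_i$ we have $g_p\ll\log H/\log z_i$ everywhere. If $s=cq\in S$ and $c(i)=c$, then
$$g_p(s)\ge\rho_i\Lambda_\infty(q)\gg\log H/\log z_i.$$
By (8), every block contributes $O(\alpha)$ to the sum in (i), and each of the $R/C$ blocks with $c(i)=c$ contributes $\gg\delta\alpha$. This proves (i).

### 5.2. Truncated products

For $\mathcal Q\subseteq\mathcal P_{\le j}$ and an integer $n\ge0$, define the following function of $y$:
$$\nu_j(\mathcal Q,n)=\sum_{\substack{\mathcal A\subseteq\mathcal Q\\|\mathcal A|\le n}}\ \prod_{p\in\mathcal A}(a_p+f_{p,j})\prod_{p\in\mathcal Q\setminus\mathcal A}(1-a_p).\tag{11}$$
Every summand is nonnegative. Without the restriction on $|\mathcal A|$, the sum would be $\prod_{p\in\mathcal Q}(1+f_{p,j})$.

For $\sigma\le x\le3\sigma$, let $\mathcal E_j(x)$ be the supremum of $|\mathbb E_P\,\nu_j(\mathcal Q,n)-1|$ over

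- all sets $\mathcal Q\subseteq\mathcal P_{\le j-1}$;
- all integers $n$ with $(K+x)m\le n\le2Km$;
- all finite progressions $P$ with at least $e^{2xH}$ terms and difference coprime to $q_{\mathcal Q}$.

Define $\mathcal E_j^+(x)$ in the same way, but allowing $\mathcal Q\subseteq\mathcal P_{\le j}$. Both quantities are nonincreasing in $x$, and $\mathcal E_1=0$.

We use the following **splitting** of a progression. Suppose that $|P|\ge e^{2(x+\beta)H}$ with $\beta H\ge1$, that $J\subseteq\mathcal P$ has $|J|\le\beta m$, and that the difference of $P$ is coprime to $q_J$. Then $q_J\le e^{3\beta H/2}$. So each class modulo $q_J$ meets $P$ in a progression with at least $e^{2xH}$ terms. Its length is $|P|/q_J$, with relative error at most $e^{-2\sigma H}$.

**Lemma 6 (adding a block).** *For $1\le j\le r$ and $\sigma\le x\le2\sigma$,*
$$\mathcal E_j^+(x)\le\max\{1,\mathcal E_j(x)\},\qquad\mathcal E_j^+(x+\sigma)\le\mathcal E_j(x+\sigma)+e^{-4m}(1+\mathcal E_j(x)).$$

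*Proof.* Let $\mathcal Q\subseteq\mathcal P_{\le j}$ and $\mathcal Q_0=\mathcal Q\setminus\mathcal P_j$. We have $f_{p,j}=0$ for $p\in\mathcal P_j$. So replacing the condition $|\mathcal A|\le n$ in (11) by $|\mathcal A\cap\mathcal Q_0|\le n$ gives exactly $\nu_j(\mathcal Q_0,n)$. Thus
$$0\le\nu_j(\mathcal Q,n)\le\nu_j(\mathcal Q_0,n),$$
which proves the first claim.

Put $b=\lfloor\sigma m\rfloor$. Every set $\mathcal A$ contributing to the difference of these two functions has more than $n$ elements, and hence at least $\binom nb$ subsets of size $b$. Therefore
$$\nu_j(\mathcal Q_0,n)-\nu_j(\mathcal Q,n)\le\binom nb^{-1}\sum_{\substack{J\subseteq\mathcal Q\\|J|=b}}\nu_j(\mathcal Q_0\setminus J,n)\prod_{p\in J}(a_p+f_{p,j}).$$
Take $P$ and $n$ as in the definition of $\mathcal E_j^+(x+\sigma)$, and split $P$ modulo $q_J$. By (9) and (10), the average of the right side is at most
$$2(1+\mathcal E_j(x))\binom nb^{-1}\frac{(C_1\lambda m)^b}{b!}\le2(1+\mathcal E_j(x))\Big(\frac{C_1\lambda}K\Big)^b.$$
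Here we used $n-b\ge Km$. The second claim follows from the choice of $K$. ∎

Put $\beta_j=(\log z_j)^{-1/4}$ for $j<r$, and $\beta_r=\beta_1$. Since $z_1$ is large,
$$\sum_{j\le r}\sqrt{\beta_j}\le\sigma/20.$$
Also $\beta_j\ge(\log H)^{-1/40}$ for every $j$.

**Lemma 7 (raising the sieve level).** *For $1\le j\le r$ and $\sigma\le x\le3\sigma-\beta_j$,*
$$\mathcal E_{j+1}(x+\beta_j)\le e^{\sqrt{\beta_j}\,m}\big(\mathcal E_j^+(x)+e^{-4m}\big).$$

*Proof.* Write $\beta=\beta_j$ and $\Delta_p=f_{p,j+1}-f_{p,j}$. Take $\mathcal Q,n,P$ as in the definition of $\mathcal E_{j+1}(x+\beta)$. Expanding (11) gives
$$\nu_{j+1}(\mathcal Q,n)=\sum_{\substack{J\subseteq\mathcal Q\\|J|\le n}}\nu_j(\mathcal Q\setminus J,n-|J|)\prod_{p\in J}\Delta_p.\tag{12}$$

**Terms with $|J|\le\beta m$.** Split $P$ modulo $q_J$, noting that $n-|J|\ge(K+x)m$. The average of the term indexed by $J$ is $\prod_{p\in J}\mathbb E\Delta_p$, with an error of at most
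$$\big(2\mathcal E_j^+(x)+e^{-2\sigma H}\big)\prod_{p\in J}\mathbb E|\Delta_p|.$$
The main term is $1$ for $J=\varnothing$, and $0$ otherwise. By (1), (9) and (10),
$$\sum_{|J|\le\beta m}\ \prod_{p\in J}\mathbb E|\Delta_p|\le\beta^{-\beta m}e^{2C_1\lambda\beta m}\le\tfrac12e^{\sqrt\beta\,m}.$$
It now suffices to show that the other terms of (12) contribute at most $e^{-5m}$ in absolute value.

**Terms with $|J|>\beta m$.** Expand once more:
$$\nu_j(\mathcal Q\setminus J,n-|J|)=\sum_{J'}\eta_{J,J'}\prod_{p\in J'}f_{p,j}.$$
Here $J'\subseteq\mathcal Q\setminus J$ and $|J|+|J'|\le n$. We may assume $J'\subseteq\mathcal P_{\le j-1}$, since $f_{p,j}=0$ for $p\in\mathcal P_j$. After parametrising $P$ by $1\le t\le T$, the function $\eta_{J,J'}$ has the form (3). Its family $\mathcal F$ consists of the subsets of $\mathcal Q\setminus(J\cup J')$ of size at most $n-|J|-|J'|$.

Apply Lemma 4 to each pair $(J,J')$, with
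$$I=J\cup J',\qquad L=z_{\min(j,R)}^\alpha,\qquad W=W_{\min(j,R)}.$$
The numbers $L$ and $W$ range over a finite set independent of $H$. Choose $B\subseteq J$ of size $\min\{|J|,\lfloor\sigma m/10\rfloor\}$. Then
$$|B|\ge\beta m,\qquad|B|\ge\frac{\sigma|J|}{40K}.\tag{13}$$
Each $\Delta_p$ is $(\Lambda_{z_{j+1}}-\Lambda_{z_j})\circ u_p$ times a constant in $[0,1]$, so Lemma 3 supplies the mixing hypothesis. By (13), condition (4) follows from
$$\log(1/\tau)\ge\log(4/\theta)+4kL\beta^{-1}\log N.\tag{14}$$
There are at most $3^{2Lm}$ pairs $(J,J')$, so the terms $e^{-\sigma H}$ in (5) sum to at most $e^{-\sigma H/2}$. We show that the first terms on the right of (5) sum to at most $e^{-6m}$.

*Case $j<r$.* Write $z=z_j$, and take
$$Y=(\log z)^3,\qquad\theta=z^{-1/3},\qquad\tau=e^{-\sqrt z}+H^{-1/2}.$$
This $Y$ is admissible because $|f_{p,j}|,|\Delta_p|\ll\log z_{j+1}\le(\log z)^2$.

The right side of (14) is at most $z^{2/5}$, since $L\le z^\alpha$ and $\log W\ll z^{1/4}$. It is also $O((\log H)^{1/10})$, since $z\le Z$ and $L,N$ are bounded independently of $H$. The left side is at least $\min\{\sqrt z,\frac12\log H\}-1$. So (14) holds.

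By (13) and the choice of $\alpha$, we have $\theta^{|B|/2^{k+1}}\le z^{-2\alpha|J|}$. Moreover,
$$\sum_{|J|>\beta m}z^{-2\alpha|J|}\le z^{-\alpha\beta m}(1+z^{-\alpha})^{2Lm}\le z^{-\alpha\beta m}e^{2m}.$$
Put $z^-=\exp(\sqrt{\log z})$, which equals $z_{j-1}$ when $j>1$. Then $|\mathcal P_{\le j-1}|\le2z^-m$. By (1), there are at most $(z^-)^{2Km}e^{2m}$ choices of $J'$. The total is therefore at most
$$\exp\Big(m\big[6+6K\log\log z+2K(\log z)^{1/2}-\alpha(\log z)^{3/4}\big]\Big)\le e^{-6m},$$
because $z\ge z_1$.

*Case $j=r$.* Now $\beta$ is independent of $H$. Take
$$A=2^{k+1}(4K+1)/\beta,\qquad Y=(\log H)^2,\qquad\theta=(\log H)^{-A},\qquad\tau=\theta^2.$$
Condition (14) holds for large $H$. By (13), the total is at most
$$3^{2Lm}e^{2m}(\log H)^{-m}\le e^{-6m}.$$
This completes the proof. ∎

### 5.3. Proof of (ii)

Put $x_j=\sigma+\sum_{i<j}\beta_i\le2\sigma$ and
$$M_j=\max\{1,\ \mathcal E_j(x_j),\ e^{4m}\mathcal E_j(x_j+\sigma)\}.$$
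Then $M_1=1$, and Lemmas 6 and 7 give $M_{j+1}\le4e^{\sqrt{\beta_j}\,m}M_j$. Hence $M_{r+1}\le4^re^{\sigma m}\le e^{2m}$, and so
$$\mathcal E_{r+1}(3\sigma)\le e^{-2m}.\tag{15}$$

Define $\nu=\nu_{r+1}(\mathcal P,n)$ with $n=\lfloor2Km\rfloor$. Let $J$ and $P$ be as in (ii). Since the summands of (11) are nonnegative,
$$\nu_{r+1}(\mathcal P\setminus J,n-|J|)\prod_{p\in J}g_p\ \le\ \nu\ \le\ \nu_{r+1}(\mathcal P\setminus J,n)\prod_{p\in J}g_p.$$
We have $n-|J|\ge(K+3\sigma)m$ and $q_J^2\le e^{3\sigma H}$. Each class $y_0\bmod q_J^2$ meets $P$ in a progression of length $(1+O(e^{-\sigma H}))|P|/q_J^2\ge e^{6\sigma H}$. Applying (15) on this progression to both bounds gives
$$\mathbb E_{y\in P}\,\nu(y)1_{y\equiv y_0\ (q_J^2)}=\big(1+O(e^{-2m})\big)\prod_{p\in J}\frac{g_p(y_0)}{p^2}.$$
Summing over the classes in $E$ proves (ii), and with it Proposition 5. ∎

## 6. Proof of Theorem 2

Put $\sigma=\varepsilon/11$. Choose $\lambda$ large in terms of $\sigma,\delta,C$, and apply Proposition 5. Define the set of uncovered targets
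$$U(y)=\{s\in S:\text{ no }p\in\mathcal P\text{ satisfies }p\,\|\,y-s\}.$$
For a fixed $p>H$, the events $p\,\|\,y-s$ are disjoint as $s$ varies in $S$. Since $\mu$ is a product measure, (i) gives
$$\mu(X\subseteq U)\le e^{-\lambda|X|}\qquad(X\subseteq S).\tag{16}$$

**A small exceptional set.** By (16) and Markov's inequality, $\mu(|U|\le m/\lambda^3)\ge\frac12$. By (1) with $\gamma=\lambda^{-3}$, the set $S$ has at most $\frac12e^{m/\lambda^2}$ subsets of size at most $m/\lambda^3$. So there is $S_0\subseteq S$ with
$$|S_0|\le m/\lambda^3,\qquad\mu(U\subseteq S_0)\ge e^{-m/\lambda^2}.\tag{17}$$

Assign distinct primes $p_s\in\mathcal I\cap(H,2H]$ to the elements $s$ of $S_0$ and to the positive integers $s\le C\sqrt H$. At most $2m/\lambda^3$ primes are needed, and $(\delta+o(1))m$ are available. Impose the congruences
$$y\equiv s+p_s\pmod{p_s^2}.$$
Their total modulus is at most $(2H)^{4m/\lambda^3}\le\frac12e^{\sigma H}$, and is coprime to the difference of $P$. They therefore hold on a finite subprogression $P'\subseteq P$ with at least $e^{10\sigma H}$ terms and difference coprime to $q_{\mathcal P}$.

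It remains to find $y\in P'$ with $U(y)\subseteq S_0$. For an event $E$, write $\nu(E)=\mathbb E_{y\in P'}\,\nu(y)1_E(y)$. We will show that $\nu(U\subseteq S_0)>0$.

We use Bonferroni's inequality twice. It states that, for $e_i\in\{0,1\}$ and $d\ge1$,
$$\Big|\prod_i(1-e_i)-\sum_{|J|<d}(-1)^{|J|}\prod_{i\in J}e_i\Big|\le\sum_{|J|=d}\ \prod_{i\in J}e_i.\tag{18}$$

**Inclusion–exclusion over primes.** Let $b=\lceil m/\lambda^2\rceil$, and let $X\subseteq S$ with $|X|\le b$. Let $e_p$ be the indicator that $p\,\|\,y-s$ for some $s\in X$. By (i),
$$\sum_{p\in\mathcal P}\mu(e_p=1)\le\Theta:=2C_1m/\lambda.$$
Apply (18) with $d=\lfloor\sigma m\rfloor$, under both $\mu$ and $\nu$. Every product of at most $d$ of the $e_p$ is covered by (ii). Hence
$$|\nu(X\subseteq U)-\mu(X\subseteq U)|\le e^{-m}e^\Theta+3\Theta^d/d!\le e^{-m/2},\tag{19}$$
since $\lambda$ is large in terms of $C_1$ and $\sigma$.

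**Inclusion–exclusion over targets.** Now apply (18) with $d=b$ to the indicators of the events $s\in U$, for $s\in S\setminus S_0$. By (1), the set $S$ has at most $e^{m/4}$ subsets of size at most $b$. So (16) and (19) give
$$\begin{aligned}
|\nu(U\subseteq S_0)-\mu(U\subseteq S_0)|
&\le e^{-m/4}+2\binom{|S|}{b}e^{-\lambda b}\\
&\le e^{-m/4}+2\big(2eC\lambda^2e^{-\lambda}\big)^b\\
&\le e^{-m/4}+2e^{-m/(2\lambda)}.
\end{aligned}$$
For large $\lambda$ and $H$, this is smaller than $e^{-m/\lambda^2}$. By (17), $\nu(U\subseteq S_0)>0$.

Thus some $y\in P'$ has $U(y)\subseteq S_0$. For this $y$, every target in $S\setminus S_0$ is covered by a prime of $\mathcal P$, and every remaining target $s$ is covered by $p_s$. This proves Theorem 2, and hence Theorem 1. ∎
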